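\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\R}{\mathscr R}
\newcommand{\W}{\mathscr W}
\newcommand{\G}{\mathscr G}
\newcommand{\M}{\mathscr M}
\newcommand{\E}{\mathscr E}
\newcommand{\Sc}{\mathscr S}
\newcommand{\He}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
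\DeclareMathOperator{\Ind}{Ind}

\title{Integral and modular blocks of $GL(n,F)$ and its inner forms:\\ reduction to the principal block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an inner form of $GL_n$ over a non-archimedean local field $F$ of residue characteristic $p$, and let $\ell\neq p$. We prove that every block of smooth representations of $G$, over $\Zl$ or over an algebraically closed field of characteristic $\ell$, is equivalent to the principal block of a product of groups of the same kind. For $GL_n(F)$ with $F$ of characteristic $0$, we describe every $\Zl$-block as the category of modules over an explicit algebra built from Langlands parameters. We deduce Dat's functoriality conjecture for $\Zl$-blocks, including its compatibility with the Langlands transfer.
\end{abstract}

\section*{Introduction}

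Let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$. Let $D$ be a central division $F$-algebra of reduced degree $d$, and put $G=GL_m(D)$. We fix a prime $\ell\ne p$ and write $\R_R(G)$ for the category of smooth representations of $G$ over a commutative $\Zl$-algebra $R$. A \emph{block} is an indecomposable direct factor of this category. The \emph{principal}, or unipotent, block is the one containing the trivial representation.

\smallskip
This paper has two aims. The first is to prove that, when $R$ is $\Zl$ or an algebraically closed field of characteristic $\ell$, \emph{every block of $\R_R(G)$ is equivalent to the principal block of a group $\prod_iGL_{n_i}(D_i)$}, where $D_i$ is a central division algebra over a finite extension $F_i$ of $F$, Brauer equivalent to $D\otimes_FF_i$ (theorem \ref{thm:main}). There is no condition on $p$, $\ell$ or $D$. The second aim concerns $GL_n(F)$ when $F$ has characteristic $0$. We show that each $\Zl$-block, the principal one included, is the category of modules over an algebra
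\[
\Sc_\phi=\{f\in\End_{Z_\phi}(N_\phi)\mid f(\mathfrak a_\phi)\subset\mathfrak a_\phi\},
\]
where $Z_\phi\subset N_\phi$ are commutative rings of functions on Langlands parameters and $\mathfrak a_\phi$ is an explicit ideal of $N_\phi$ (theorem \ref{thm:algebra}). From this we deduce \emph{an equivalence with a principal block that realizes the Langlands transfer on irreducible $\Ql$-representations} (theorem \ref{thm:dat}), as conjectured by Dat in \cite[1.2.2, 1.2.3]{Dat17}.

\smallskip
The blocks were determined by Vign\'eras \cite{Vig98} and Helm \cite{Hel16a} for $GL_n(F)$, and by S\'echerre and Stevens \cite{SS} for inner forms in characteristic $\ell$. Our starting point is the theorem of Chinello \cite{Chi}: over an algebraically closed field, every block of $G$ is equivalent to some level-$0$ block of a product of similar groups. Dat and Fintzen \cite{DF} have since proved a reduction to level $0$ over $\overline{\mathbb Z}[1/p]$ for tame groups. Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} formulate such a reduction in terms of endo-parameters and point out that for inner forms of $GL_n$ it follows from Chinello's work. We include a short deduction over $\Zl$, and claim no novelty for that statement.

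\smallskip
Less was known about the passage from level $0$ to the principal block. Dat \cite{Dat18} carried it out for $D=F$, using the Morita equivalences of Bonnaf\'e and Rouquier \cite{BR}, and left open the compatibility with the Langlands transfer. For $D\neq F$, the case of supercuspidal blocks is due to Drevon and S\'echerre \cite{DS}. As for the principal block of $GL_n(F)$ itself, Vign\'eras \cite{Vig03} described a subcategory of it by a Schur algebra, and Berry \cite{Ber} studied its derived category.

\smallskip
The idea behind both parts is that the Whittaker functor $\V$ recovers the integral structure from the theory in characteristic $0$. For finite general linear groups we use it to build equivalences of blocks that commute strictly with Harish-Chandra induction and with field automorphisms. The main input is the computation of the endomorphism ring of the Gelfand--Graev representation \cite{LS}. The level-$0$ category of $G$ is a twisted trace of the resulting monoidal category, so the equivalences pass to $G$. For $GL_n(F)$ we show that $\V$ is faithful on projective representations, even modulo $\ell$. A morphism between projectives is therefore integral as soon as it preserves the Whittaker lattices, and these lattices are known from the theorem of Helm and Moss \cite{HM}.

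\smallskip
Several ideas are borrowed. The use of coefficient systems to pass from finite to $p$-adic groups is Dat's \cite{Dat18}. The braiding is that of Joyal and Street \cite{JS}, and our traces are twisted versions of Ponto's shadows \cite{Pon}. Categorical traces were applied to the Jordan decomposition for finite groups by Eteve \cite{Ete}. The role of $\V$ is modelled on Soergel's functor \cite{Soe}, and the definition of $\Sc_\phi$ is close to the residue construction of affine Hecke algebras \cite{GKV}.

\smallskip
One natural statement is not reached. For $D\ne F$ we do not prove that the equivalence of theorem \ref{thm:main} can be chosen compatibly with the Jacquet--Langlands and Langlands correspondences. The restriction on the characteristic of $F$ in the second part comes from \cite{HM}.

\smallskip
Section \ref{sec:prel} contains generalities on projective generators and traces. Section \ref{sec:level0} gives the reduction to level $0$ over $\Zl$. Section \ref{sec:finite} treats finite general linear groups, and section \ref{sec:principal} proves the reduction to the principal block. Section \ref{sec:split}, which is independent of sections \ref{sec:level0}--\ref{sec:principal}, is devoted to $GL_n(F)$.

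\section{Preliminaries}\label{sec:prel}

Categories and functors are $\Zl$-linear. A subscript $\Q$ denotes extension of scalars to $\Ql$.

\subsection{Projective generators}\label{par:gen}

Let $H$ be a locally profinite group with an open pro-$p$-subgroup. An element of $\Zl$ acts on a simple object of $\R_{\Zl}(H)$ either by zero or bijectively. So a simple object is an irreducible representation over $\Ql$ or over $\Fl$. A family of projective objects generates a direct factor containing them as soon as every simple object of that factor is a quotient of one of them.

By a \emph{progenerator} we mean a finitely generated projective generator. If $P$ is a progenerator of a direct factor $\mathscr C$, then $\Hom(P,-)$ is an equivalence $\mathscr C\simeq\Mod\text{-}\End(P)$. The objects of $\mathscr C$ equipped with an action of a commutative $\Zl$-algebra $R$ form a direct factor of $\R_R(H)$, with progenerator $P\otimes R$ and algebra $\End(P)\otimes R$. In particular, equivalences over $\Zl$ extend to every $R$. For a product of two groups, the external tensor product of progenerators is a progenerator of a direct factor, and its endomorphism algebra is the tensor product of the two algebras.

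\subsection{Traces on a monoidal category}

Let $\W$ be a small strict monoidal category, with product written as juxtaposition, and let $\sigma$ be a strict monoidal automorphism of $\W$.

\begin{defin}
A \emph{trace} on $(\W,\sigma)$ is a contravariant functor $V$ from $\W$ to $\Zl$-modules, together with natural isomorphisms $t_{X,Y}:V(XY)\to V(Y\sigma(X))$ such that
\[
t_{XX',Y}=t_{X',Y\sigma(X)}\circ t_{X,X'Y}.
\]
Traces form a category $\Tr(\W,\sigma)$.
\end{defin}

A strict monoidal functor that commutes with the automorphisms, is fully faithful and is surjective on objects induces an equivalence on traces. We write $\W_1\otimes\W_2$ for the category whose objects are pairs and whose morphism modules are tensor products.

\begin{lemma}\label{lem:tensor}
If a direct factor of $\Tr(\W_i,\sigma_i)$ is equivalent to $\Mod\text{-}A_i$ for $i=1,2$, then the corresponding factor of $\Tr(\W_1\otimes\W_2,\sigma_1\otimes\sigma_2)$ is equivalent to $\Mod\text{-}(A_1\otimes A_2)$.
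\end{lemma}

\begin{proof}
We have $(X_1,X_2)=(X_1,1)(1,X_2)=(1,X_2)(X_1,1)$. So a trace on the tensor product is a bifunctor with a trace structure in each variable, the two structures commuting. This is a trace on $\W_1$ with values in $\Tr(\W_2,\sigma_2)$. On the factor in question it is a trace on $\W_1$ with an action of $A_2$, that is, a module with commuting actions of $A_1$ and $A_2$.
\end{proof}

\begin{lemma}\label{lem:cyclic}
Let $\sigma_b$ act on $\W^{\otimes b}$ by $(X_0,\dots,X_{b-1})\mapsto(\sigma X_{b-1},X_0,\dots,X_{b-2})$. Sending $V$ to the functor $(X_j)\mapsto V(X_{b-1}\cdots X_0)$ gives an equivalence $\Tr(\W,\sigma)\simeq\Tr(\W^{\otimes b},\sigma_b)$.
\end{lemma}

\begin{proof}
Every object of $\W^{\otimes b}$ is a product of commuting objects, each concentrated in one slot. A trace structure on a functor $V$ on $\W^{\otimes b}$ therefore amounts to natural isomorphisms $m_j(A)$ of the following kind. The move $m_j(A)$ removes a left factor $A$ from slot $j$ and appends it on the right of slot $j+1$; for $j=b-1$ it appends $\sigma A$ to slot $0$. The relations are that $m_j(AA')=m_j(A')m_j(A)$, and that $m_j(A)$ commutes with $m_{j'}(A')$ when $j\ne j'$ and $A,A'$ are left factors of the slots $j,j'$.

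Let $b\ge2$. Put $V'(X_1,\dots,X_{b-1})=V(1,X_1,\dots,X_{b-1})$ and
\[
\iota=m_0(X_0):V(X_0,X_1,\dots,X_{b-1})\to V'(X_1X_0,X_2,\dots,X_{b-1}).
\]
The relations give $\iota\, m_0(A)=\iota$ and $\iota\, m_j(A)=m_j(A)\,\iota$ for $0<j<b-1$. They also give $\iota\, m_{b-1}(A)=m'(A)\,\iota$, where $m'(A)=m_0(\sigma A)m_{b-1}(A)$ acts on $V'$. Thus $\iota$ identifies $m_0$ with the identity, and the other moves with the moves $m_1,\dots,m_{b-2},m'$ on $V'$. Taking $X_0=1$, we see that the latter satisfy the relations for $b-1$ slots. Conversely, any trace $V'$ with $b-1$ slots gives one with $b$ slots in which $m_0$ is the identity. We conclude by induction on $b$.
\end{proof}

\section{Reduction to level $0$ over $\Zl$}\label{sec:level0}

In this section we make Chinello's equivalence integral. For a product $B^\times$ of groups $GL_{m_j}(D_j)$, let $K$ be the standard maximal compact subgroup and $K^1$ its pro-$p$-radical. The \emph{level-$0$ category} $\R^0_R(B^\times)$ consists of the representations generated by their $K^1$-invariants. It is a direct factor with progenerator $\ind_{K^1}^{B^\times}1$. The associated Hecke algebra $\He_R(B^\times,K^1)$ has as a basis the characteristic functions $f_x$ of the double cosets $K^1xK^1$.

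We use the following results of \cite[\S\S3--5]{Chi}, which rest on \cite{MS,SS}. Let $R$ be $\Ql$ or $\Fl$. To each formal sum $\Theta$ of endo-classes occurring in $G$ are attached an open pro-$p$-subgroup $J^1$ of $G$, an irreducible $R$-representation $\eta$ of $J^1$, and a subgroup $B^\times_\Theta\cong\prod_jGL_{m_j}(D_j)$. They are denoted $\mathbf J^1_{max}$, $\boldsymbol\eta_{max}$ and $B_L^\times$ in \cite{Chi}. Here $D_j$ is central over a finite extension $E_j$ of $F$ and is Brauer equivalent to $D\otimes_FE_j$. The representation $\eta$ over $\Fl$ is the reduction of the one over $\Ql$.
\begin{itemize}
\item[(C1)] The $\ind_{J^1}^G\eta$ are progenerators of the factors of a decomposition of $\R_R(G)$ indexed by $\Theta$.
\item[(C2)] The intertwining set of $\eta$ is $J^1B_\Theta^\times J^1$, and each non-zero intertwining space has dimension $1$.
\item[(C3)] There is an algebra isomorphism $\theta:\He_R(B_\Theta^\times,K^1)\to\He_R(G,\eta)$ such that $\theta(f_x)$ has support $J^1xJ^1$.
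\end{itemize}

\begin{prop}\label{prop:level0}
There is an equivalence $\R_{\Zl}(G)\simeq\prod_\Theta\R^0_{\Zl}(B_\Theta^\times)$.
\end{prop}

\begin{proof}
The group ring over $\Zl$ of a finite $p$-group is a product of matrix rings whose sizes are powers of $p$. So $\eta$ has a stable lattice $\eta_0$, unique up to homothety, and $P_\Theta=\ind_{J^1}^G\eta_0$ is finitely generated and projective. By (C1) and paragraph \ref{par:gen}, the $P_\Theta$ generate $\R_{\Zl}(G)$. For $\Theta\neq\Theta'$ the module $\Hom(P_\Theta,P_{\Theta'})$ is torsion-free and vanishes over $\Ql$, so it is zero. It remains to identify $\He_{\Zl}(G,\eta_0)$ with $\He_{\Zl}(B_\Theta^\times,K^1)$.

By (C2), the functions in $\He_{\Zl}(G,\eta_0)$ supported on $J^1xJ^1$ form a free module of rank one. Let $\Phi_x$ be a generator. Over $\Ql$ write $\theta(f_x)=c_x\Phi_x$, and let $v(x)$ be the $\ell$-adic valuation of $c_x$. We show that $v$ is a homomorphism.

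The restrictions of $\eta$ and $\eta^x$ to $J^1\cap(J^1)^x$ have exactly one common irreducible constituent $\rho$, which has multiplicity one in each. The maps $\Phi_x(x)$ and $\Phi_{x^{-1}}(x^{-1})$ are isomorphisms between the $\rho$-parts of the lattices. Taking traces, the coefficient of the identity in $\Phi_x\Phi_{x^{-1}}$ is a unit times $[J^1xJ^1:J^1]\dim\rho/\dim\eta$, so it is a unit. The same coefficient in $f_xf_{x^{-1}}$ is a power of $p$. Hence $v(x^{-1})=-v(x)$.

Suppose that $f_z$ occurs in $f_xf_y$ with a unit coefficient. Since $\Phi_x\Phi_y$ is integral, $v(z)\ge v(x)+v(y)$. The anti-automorphism $f_x\mapsto f_{x^{-1}}$ gives the same inequality for the inverses. Hence $v(z)=v(x)+v(y)$.

Let $x$ be an element of $K$ or of the normalizer of the standard Iwahori subgroup. Then $H=K^1\cdot xK^1x^{-1}$ is a pro-$p$-subgroup of $K$, and $f_xf_y$ is a power of $p$ times the characteristic function of $HxyK^1$. Therefore $v(xy)=v(x)+v(y)$ for all $y$. Such elements $x$ generate $B_\Theta^\times$, so $v$ is a homomorphism to $\Q$, trivial on compact subgroups.

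Choose an unramified character $\chi:B_\Theta^\times\to\Ql^\times$ of valuation $-v$. The isomorphism $f_x\mapsto\chi(x)\theta(f_x)$ sends each $f_x$ to a unit multiple of $\Phi_x$.
\end{proof}

\section{Finite general linear groups}\label{sec:finite}

In this section $k$ is a field with $Q$ elements, $Q$ is a power of $p$, and $\G_n=GL_n(k)$. We organize the projective $\Zl\G_n$-modules into a monoidal category, and we show that it is a tensor product of unipotent categories (theorem \ref{thm:finite}).

\subsection{The category $\W(k)$}

We write $X\times Y$ for Harish-Chandra induction along the upper triangular parabolic subgroup. For a composition $\lambda$ of $n$, let $\M_\lambda$ be the standard Levi subgroup and $e_\lambda$ the idempotent that averages over the corresponding unipotent radical. A fixed non-trivial character of $\mathbb F_p$, composed with the trace, defines a generic character of the upper unitriangular group which is invariant under $\mathrm{Aut}(k)$. Let $\eps_n$ be its idempotent. Put $\Gamma_n=\Zl\G_n\eps_n$ and $\V(X)=\eps_nX=\Hom(\Gamma_n,X)$.

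Let $\mu$ be the group of roots of unity of order prime to $p$ in $\Ql$. We fix norm-compatible generators of the groups $\mathbb F_{p^n}^\times$ and identify a character with its value on the generator. By Green \cite{Gre}, the cuspidal $\Ql$-representations of $\G_n$ are then \emph{labelled} by the orbits of size $n$ of $x\mapsto x^Q$ on $\mu$. Composing with the automorphism $x\mapsto x^p$ of $k$ raises labels to the power $p$. The cuspidal supports for $\G_n$ form the set $X_n$ of multisets of $n$ elements of $\mu$ that are stable under $x\mapsto x^Q$.

Call an orbit $z$ \emph{$\ell$-regular} if its elements have order prime to $\ell$. A cuspidal representation has \emph{type} $z$ if its label is the orbit of $\zeta y$, with $\zeta\in z$ and $y$ of $\ell$-power order. We use the following known facts.
\begin{itemize}
\item[(F1)] Evaluation at the block antidiagonal permutation matrix gives a natural and associative isomorphism $\V(X\times Y)\cong\V(X)\otimes\V(Y)$. Over $\Ql$, each cuspidal support carries exactly one irreducible representation with $\V\neq0$, called generic, and for it $\dim\V=1$. Thus $\End(\Gamma_n)_\Q$ is the ring of functions on $X_n$. See \cite[III.1--2]{Vig96}.
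\item[(F2)] The subring $\End(\Gamma_n)$ consists of the functions given by symmetric polynomials with coefficients in $\Zl$. This is the theorem of Li and Shotton \cite{LS} for $GL_n$: there are no bad primes, and the Brauer characters in defining characteristic are generated by the exterior powers. See also \cite{Hel20}.
\item[(F3)] The central idempotent of $\Ql\G_{n|z|}$ that cuts out the cuspidal supports made of representations of type $z$ has coefficients in $\Zl$ \cite{BM}. Every cuspidal irreducible $\Fl$-representation has $\V\ne0$ and is the reduction of a cuspidal $\Ql$-representation \cite[III.2]{Vig96}.
\item[(F4)] Let $u$ be the permutation matrix exchanging two blocks of sizes $a$ and $b$. The element $e_{(a,b)}ue_{(b,a)}$ defines a natural isomorphism $c_{X,Y}:X\times Y\to Y\times X$ over $\Zl$ \cite{HL}. These isomorphisms form a braiding \cite{JS}. If $u$ permutes the blocks of $\alpha$ into $\beta$, their composite along a reduced expression of $u$ is given by $e_\alpha ue_\beta$.
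\end{itemize}

A \emph{letter} is a pair $(z,n)$ with $z$ an $\ell$-regular orbit and $n\ge1$. Its \emph{size} is $n|z|$. Let $\eps_{(z,n)}$ be the product of $\eps_{n|z|}$ with the idempotent of (F3). For a word $w=w_1\cdots w_r$ whose letters have sizes $\lambda$, of total size $m$, put
\[
\eps_w=e_\lambda(\eps_{w_1}\otimes\dots\otimes\eps_{w_r}),\qquad\Gamma_w=\Zl\G_m\eps_w=\Gamma_{w_1}\times\dots\times\Gamma_{w_r}.
\]

\begin{defin}
Let $\W(k)$ be the strict monoidal category whose objects are the words and whose morphisms $w\to w'$ are the maps $\Gamma_w\to\Gamma_{w'}$. These are the right multiplications by elements of $\eps_w\Zl\G_m\eps_{w'}$, and there are no non-zero morphisms between words of different sizes. For a set $Z$ of $\ell$-regular orbits, $\W_Z(k)$ is the full subcategory of words in the letters $(z,n)$ with $z\in Z$. We write $\W_1(k)$ when $Z$ consists of the orbit of $1$.
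\end{defin}

The group $\mathrm{Aut}(k)$ acts strictly on $\W(k)$ through its action on the group rings. Every simple $\Zl\G_m$-module has a Harish-Chandra restriction with a cuspidal simple subquotient. By (F3) it is a quotient of some $\Gamma_w$. So the $\Gamma_w$ of size $m$ generate the category of $\Zl\G_m$-modules.

\subsection{Generators of $\W(k)$}

We distinguish four kinds of morphisms.
\begin{itemize}
\item The \emph{endomorphisms of a letter}, viewed as functions on cuspidal supports. We put $E_w=\bigotimes_i\End(w_i)$.
\item The \emph{splits} $\Delta_w:(z,n)\to w$, for $w=(z,n_1)\cdots(z,n_r)$ with $\sum n_i=n$. By (F1),
\[
\Hom((z,n),w)=\V(\Gamma_w)=\textstyle\bigotimes_i\V(\Gamma_{w_i})=E_w,
\]
and $\Delta_w$ is the element corresponding to $1$. Thus $\Hom((z,n),w)=E_w\Delta_w$.
\item The \emph{merges}, by which we mean all morphisms from a word to a letter.
\item The \emph{crossings} $T_{w,w'}$, defined by the next lemma.
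\end{itemize}

\begin{lemma}\label{lem:braid}
On $\Ql$-representations there is a braiding $T$ such that $\V(T)$ is the flip of the tensor factors. On words it is an isomorphism of $\W(k)$, equal to $c$ times a unit of $E_{ww'}$. If $\rho\not\cong\rho'$ are cuspidal, with $\rho$ a representation of $\G_a$, then
\begin{equation}\label{eq:quad}
T_{\rho',\rho}T_{\rho,\rho'}=1,\qquad(T_{\rho,\rho}-1)(T_{\rho,\rho}+Q^a)=0.
\end{equation}
\end{lemma}

\begin{proof}
By naturality, $\V(c_{X,Y})$ is the flip composed with a unit $\gamma$ of $\End(\Gamma_a)\otimes\End(\Gamma_b)$, where $X$ and $Y$ are modules over $\G_a$ and $\G_b$. Over $\Ql$ this unit is a function on $X_a\times X_b$, so it acts on every $X\boxtimes Y$. The hexagon identities and (F1) show that $\gamma$ is multiplicative in each variable. Hence $T=c\gamma^{-1}$ is a braiding, and the assertion on words follows.

The first relation holds because $\rho\times\rho'$ is irreducible and generic. The representation $\rho\times\rho$ has two constituents, and by Green's degree formula the generic one has $Q^a$ times the dimension of the other. The operator $c_{\rho,\rho}$ is supported on a non-trivial double coset of the parabolic subgroup, so it has trace $0$. Since $T_{\rho,\rho}$ is $1$ on the generic constituent, it is $-Q^a$ on the other.
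\end{proof}

\begin{lemma}\label{lem:gen}
\begin{enumerate}
\item The monoidal category $\W_Z(k)$ is linearly generated by the four kinds of morphisms.
\item Let $l$ be a letter and $x\in\Hom(w,l)_\Q$. Then $x$ is determined by the composites $x\circ y$ with $y\in\Hom(l,w)$. It is integral if and only if all these composites are integral.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w,w'$ have sizes $\lambda,\lambda'$. By the Bruhat decomposition, $\eps_w\Zl\G_m\eps_{w'}$ is spanned by the elements $\eps_wg\,e_\lambda ue_{\lambda'}\,g'\eps_{w'}$, where $g\in\M_\lambda$, $g'\in\M_{\lambda'}$, and $u$ is a permutation of minimal length in its double coset. Define refinements $\alpha$ of $\lambda$ and $\beta$ of $\lambda'$ by $\M_\alpha=\M_\lambda\cap u\M_{\lambda'}u^{-1}=u\M_\beta u^{-1}$. Then $e_\lambda ue_{\lambda'}=e_\alpha ue_\beta$.

Consider the right $\M_\alpha$-module $\eps_w\Zl\M_\lambda e_\alpha$. It is zero unless $w$ can be refined, by splitting its letters, to a word $v$ with sizes $\alpha$. In that case, by (F1), it is isomorphic to $\eps_v\Zl\M_\alpha$, so it is generated by an element $x_0=x_0\eps_v$. Write $\eps_wge_\alpha=x_0h$ with $h\in\Zl\M_\alpha$, and let $v'$ be the word $v$ permuted by $u$. Our element is
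\[
x_0\cdot(\eps_vu\eps_{v'})\cdot\big(\eps_{v'}(u^{-1}hu)g'\eps_{w'}\big).
\]
The first factor lies in $\eps_w\Zl\M_\lambda\eps_v$, so it is an element of $E_v$ composed with a product of splits. By (F4) and lemma \ref{lem:braid}, the second is a composite of crossings and units of the rings $E$. The third lies in $\eps_{v'}\Zl\M_{\lambda'}\eps_{w'}$, so it is a sum of products of merges.

(2) Let $\tau$ be the coefficient of $1$ in the group ring, and view $x$ in $\eps_w\Ql\G_m\eps_l$. The coefficient of $g^{-1}$ in $x$ is $\tau(gx)=\tau((\eps_lg\eps_w)x)$.
\end{proof}

\subsection{The monoidal equivalence}

Let $Z$ be a finite set of $\ell$-regular orbits. For $z\in Z$ let $k_z$ be the extension of $k$ of degree $|z|$, and choose $\zeta_z\in z$ and an integer $a_z$ prime to $\ell$. Let $\beta$ send the cuspidal representation over $k$ labelled by $\zeta_zy^{a_z}$ to the one over $k_z$ labelled by $y$, for $y$ of $\ell$-power order. This is a bijection from the cuspidal representations of type $z$ over $k$ to those of type $1$ over $k_z$. Put
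\[
\W'=\bigotimes_{z\in Z}\W_1(k_z).
\]
All the notions above extend to $\W'$ factor by factor. The crossing of two letters in different factors is the identity.

\begin{theorem}\label{thm:finite}
There is a unique $\Ql$-linear strict monoidal functor $\Phi:\W_Z(k)_\Q\to\W'_\Q$ which sends $(z,n)$ to the letter $(1,n)$ of the factor $z$, transports endomorphisms of letters by $\beta$, and preserves splits and crossings. It restricts to a functor $\W_Z(k)\to\W'$ that is fully faithful and surjective on objects.
\end{theorem}

\begin{proof}
\emph{Uniqueness.} The conditions fix $\Phi$ on $\End(l)$ and on $\Hom(l,w)=E_w\Delta_w$, for every letter $l$. By lemma \ref{lem:gen}(2) they fix it on merges. By lemma \ref{lem:gen}(1) they fix it everywhere.

\emph{Existence.} Let $\mathscr C$ be the semisimple monoidal category of finite-dimensional $\Ql$-representations of the $\G_n$ whose cuspidal supports have types in $Z$. Let $\mathscr C'$ be the analogous category for $\W'$. Consider the monoidal category generated by the cuspidal representations of types in $Z$ and by morphisms $T_{\rho,\rho'}$, subject to the braid relations and \eqref{eq:quad}. Its morphisms are spanned by the $T_u$, where $u$ is a permutation carrying one sequence of cuspidal representations to the other. By Mackey's formula the images of the $T_u$ in $\mathscr C$ form a basis of the corresponding space of morphisms. So $\mathscr C$ is the additive idempotent completion of this category. After choosing a basis of each $\V(\rho)$, the monoidal functor $\V$ sends each sequence to $\Ql$ and each $T_{\rho,\rho'}$ to $1$.

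The category $\mathscr C'$ has the same description. If $\rho$ has type $z$ and is a representation of $\G_a$, then $\beta\rho$ is a representation of $GL_{a/|z|}(k_z)$, and $|k_z|^{a/|z|}=Q^a$. So $\beta$ respects \eqref{eq:quad}. It therefore extends to a monoidal equivalence $\mathscr C\simeq\mathscr C'$ that preserves $T$ and the monoidal functor $\V$.

The object $(\Gamma_{(z,n)})_\Q$ represents $\V$ on the corresponding summand of $\mathscr C$. Hence its image is canonically isomorphic to the object $(\Gamma_{(1,n)})_\Q$ of the factor $z$. These isomorphisms and their products define a fully faithful strict monoidal functor $\Phi$. It preserves splits, because they are defined by the monoidal structure of $\V$. The other two properties hold by construction.

\emph{Integrality.} Write $\zeta=\zeta_z$ and $a=a_z$. A cuspidal support for the letter $(z,n)$ is a multiset
\[
x=\{(\zeta y_i^a)^{Q^j}\mid1\le i\le n,\ 0\le j<|z|\},
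\]
and $\beta x=\{y_i\}$. A symmetric polynomial in $x$ is a symmetric polynomial in the $y_i$. For the converse, choose $N$ such that all the roots of unity involved lie in $\mu_N$. There is $g\in\Zl[X]$ such that $g(\zeta y^a)=y$ for all $y\in\mu_N$ of $\ell$-power order, and $g$ vanishes on the elements of $\mu_N$ not congruent to $\zeta$. Indeed, take a suitable power of $X$ times the idempotent of $\Zl[X]/(X^N-1)$ attached to $\zeta$. Then
\[
\prod_{\xi\in x}(1+Ug(\xi))=\prod_i(1+Uy_i),
\]
so the elementary symmetric functions of the $y_i$ are symmetric polynomials in $x$.

By (F2), $\Phi$ is thus bijective on integral endomorphisms of letters. It is then bijective on the modules $\Hom(l,w)=E_w\Delta_w$, and on integral merges by lemma \ref{lem:gen}(2). Crossings are integral isomorphisms on both sides. Two words with the same image differ by exchanges of letters of different types, and $\Phi$ sends the corresponding crossings to identities. Lemma \ref{lem:gen}(1), applied on both sides, now shows that $\Phi$ is bijective on all integral morphisms.
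\end{proof}

\begin{rmk}\label{rmk:equiv}
Let $\sigma\in\mathrm{Aut}(k)$ preserve $Z$. Let $\sigma'$ be an automorphism of $\W'$ given by a permutation of isomorphic factors and by field automorphisms, and suppose that $\sigma'\beta=\beta\sigma$ on cuspidal representations. Both automorphisms preserve splits and crossings. Hence $\sigma'\Phi=\Phi\sigma$, by the uniqueness in theorem \ref{thm:finite}.
\end{rmk}

\section{The equivalence with a principal block}\label{sec:principal}

In this section we describe the level-$0$ category of $G=GL_m(D)$ by traces and then apply theorem \ref{thm:finite}. Let $k$ be the residue field of $D$, so that $Q=q^d$ and $K/K^1=\G_m$. Let $\varpi$ be a uniformizer of $D$ and $\sigma$ the automorphism of $k$ induced by $x\mapsto\varpi x\varpi^{-1}$. Write $\sigma^{-1}(x)=x^{q^h}$, with $h$ prime to $d$. Then $\sigma$ acts on $\W(k)$ and raises labels to the power $q^h$. The invariant of $D$ is $\pm h^{-1}/d$, where $h^{-1}$ is an inverse modulo $d$ and the sign depends only on conventions.

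\subsection{Level-$0$ representations as traces}

\begin{prop}\label{prop:trace}
The category $\R^0_{\Zl}(G)$ is equivalent to the category of traces on $(\W(k),\sigma)$ supported on words of size $m$. The trace attached to $\pi$ is $w\mapsto\eps_w\pi^{K^1}$.
\end{prop}

\begin{proof}
For $0\le a\le m$, let $P_a\subset K$ be the inverse image of the upper parabolic subgroup of type $(a,m-a)$, and put $e_a=e_{(a,m-a)}$. Let
\[
\Pi=\begin{pmatrix}0&1_{m-1}\\ \varpi&0\end{pmatrix}.
\]
Conjugation by $\Pi^a$ maps $P_a$ onto $P_{m-a}$ and induces $(g,g')\mapsto(g',\sigma g)$ on the Levi quotients. The $\Gamma_w$ generate the modules over each $\G_a$, and their external products generate the modules over each Levi subgroup. By Morita theory, a trace supported in size $m$ is therefore a $\Zl\G_m$-module $V$ together with bijections $t_a:e_aV\to e_{m-a}V$ such that
\begin{itemize}
\item[(i)] $t_a\circ g=(\Pi^ag\Pi^{-a})\circ t_a$ for $g\in P_a$;
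\item[(ii)] $t_{a+a'}=t_{a'}\circ t_a$ on $e_ae_{a+a'}V$ whenever $a+a'\le m$.
\end{itemize}
A representation $\pi$ gives such a datum, with $V=\pi^{K^1}$ and $t_a=\pi(\Pi^a)$.

For a facet $\tau$ of the reduced building, let $G_\tau^+$ be the pro-$p$-radical of its parahoric subgroup. We use the theorem of Lanard \cite{Lan}, due to Wang for $GL_n(F)$. It says that $\pi\mapsto(\pi^{G_\tau^+})_\tau$ is an equivalence from $\R^0_{\Zl}(G)$ to the category of $G$-equivariant coefficient systems $(V_\tau)$ in which, for each vertex $x$ of $\tau$, the group $G_x^+$ acts trivially on $V_x$ and $V_\tau\to V_x$ is an isomorphism onto $V_x^{G^+_\tau}$. Such a system gives a datum $(V,t)$: take for $V$ the module at the vertex of $L_0=\mathcal O_D^m$, and for $t_a$ the action of $\Pi^a$ on the module of the facet spanned by $L_0$ and $\Pi^{-a}L_0$.

We construct the inverse. Given $(V,t)$ and a lattice $L=gL_0$, put $V_L=gK\times^KV$. Suppose that $L\subset L'\subset L\varpi^{-1}$. Then $(L,L')=(gL_0,g\Pi^{-a}L_0)$ for a unique $a$ and a unique coset $gP_a$. We put
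\[
t_{L',L}[g,v]=[g\Pi^{-a},t_av]\qquad(v\in e_aV).
\]
By (i) this is well defined, and the family of these maps is $G$-equivariant. By (ii), if $L\subset L'\subset L''\subset L\varpi^{-1}$, then $t_{L'',L}=t_{L'',L'}t_{L',L}$ on the vectors fixed by the group $G_\tau^+$ of the facet spanned by the three lattices.

A facet $\tau$ is an increasing periodic lattice chain $(L_i)_{i\in\mathbb Z}$. Let $V_\tau$ be the module of families $(v_i)$ with $v_i\in V_{L_i}^{G_\tau^+}$ and $t_{L_{i+1},L_i}v_i=v_{i+1}$. By equivariance, $t_{L_{i+1},L_i}$ is a bijection on $G_\tau^+$-invariants, so each projection $V_\tau\to V_{L_i}^{G_\tau^+}$ is bijective. By transitivity, forgetting lattices defines the maps to the faces of $\tau$. We obtain a coefficient system of the required kind, whose datum is $(V,t)$. Conversely, suppose $(V,t)$ comes from a coefficient system. Then $V_L$ is its module at the vertex of $L$, and $t_{L',L}$ is the identification through the module of the facet spanned by $L$ and $L'$. So we recover that system.
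\end{proof}

Neither morphisms nor the maps $t$ change the total size of the letters of type $1$ in a word. So the traces on $(\W_1(k),\sigma)$ supported in size $m$ correspond to a direct factor $\R^1_{\Zl}(G)$ of $\R^0_{\Zl}(G)$. It contains the trivial representation. For a product of such groups we define $\R^1_{\Zl}$ as in paragraph \ref{par:gen}.

\begin{rmk}\label{rmk:principal}
Over an algebraically closed field $R$ of characteristic $\ell$, the category $\R^1_R$ is the block attached to the trivial character of the diagonal torus; see \cite{SS} and \cite[\S5.3]{Chi}. Over $\Zl$ it is also a block. Indeed, the endomorphism algebra of a progenerator is a projective $\Zl$-module, so a non-trivial central idempotent would remain non-trivial over $\Fl$.
\end{rmk}

\subsection{The category equivalence}

Let $O$ be an orbit of $x\mapsto x^q$ on the elements of $\mu$ of order prime to $\ell$. Put $f_O=|O|$ and $b_O=\gcd(f_O,d)$. Let $F_O/F$ be the unramified extension of degree $f_O$, and let $D_O$ be the central division $F_O$-algebra Brauer equivalent to $D\otimes_FF_O$.

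\begin{prop}\label{prop:unip}
There is an equivalence
\[
\R^0_{\Zl}(GL_m(D))\simeq\prod_{(n_O)}\R^1_{\Zl}\Big(\prod_OGL_{n_O}(D_O)\Big),
\]
where $(n_O)$ runs over the families of non-negative integers with $\sum_On_Of_O/b_O=m$.
\end{prop}

\begin{proof}
Let $Z$ be the finite set of $\ell$-regular $Q$-orbits of size at most $m$. It is stable under $\sigma$, and every word of size $m$ lies in $\W_Z(k)$.

Fix an orbit $O$ that is a union of elements of $Z$, choose $\zeta\in O$, and write $f=f_O$, $b=b_O$ and $d'=d/b$. Then $O$ is the union of the $Q$-orbits $z_j$ of $\zeta^{q^{hj}}$, for $0\le j<b$, each of size $f/b$. All the fields $k_{z_j}$ are equal to the field $k_O$ with $q^{fd'}$ elements. Define $\beta$ by taking $\zeta_{z_j}=\zeta^{q^{hj}}$ and $a_{z_j}=q^{hj}$. Thus the label $(\zeta y)^{q^{hj}}$ corresponds to the label $y$ in the factor $z_j$.

Since $f/b$ is prime to $d'$, we can choose $h'$ with $(f/b)h'\equiv h\pmod{d'}$, that is, $fh'\equiv hb\pmod d$. For $j<b-1$, the automorphism $\sigma$ sends the label $y$ of the factor $z_j$ to the label $y$ of the factor $z_{j+1}$. For $j=b-1$ it produces $(\zeta y)^{q^{hb}}$, which lies in the $Q$-orbit of
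\[
(\zeta y)^{q^{fh'}}=\zeta y^{q^{fh'}}.
\]
Let $\sigma_O$ be the automorphism of $k_O$ whose inverse is $x\mapsto x^{q^{fh'}}$. By theorem \ref{thm:finite} and remark \ref{rmk:equiv},
\[
\Tr(\W_Z(k),\sigma)\simeq\Tr\Big(\bigotimes_O\W_1(k_O)^{\otimes b_O},\ \bigotimes_O(\sigma_O)_{b_O}\Big),
\]
with the notation of lemma \ref{lem:cyclic}.

The pair $(k_O,\sigma_O)$ is the one attached to the central division $F_O$-algebra of degree $d'$ and invariant $\pm h'^{-1}/d'$. This invariant is equal to $\pm fh^{-1}/d$, so that algebra is $D_O$.

The category on the right is a product indexed by the total sizes $n_O$ of the words in $\W_1(k_O)^{\otimes b_O}$. The corresponding words in $\W_Z(k)$ have size $\sum n_Of_O/b_O$. By lemma \ref{lem:cyclic} and proposition \ref{prop:trace}, the traces of total size $n_O$ on $\W_1(k_O)^{\otimes b_O}$ form the category $\R^1_{\Zl}(GL_{n_O}(D_O))$. Lemma \ref{lem:tensor} identifies the factor indexed by $(n_O)$ with $\R^1_{\Zl}(\prod_OGL_{n_O}(D_O))$. We conclude by proposition \ref{prop:trace} for $G$.
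\end{proof}

\begin{theorem}\label{thm:main}
Let $G=GL_m(D)$ and let $R$ be a commutative $\Zl$-algebra. There is an $R$-linear equivalence
\[
\R_R(G)\simeq\prod_{\mathfrak b}\R^1_R(G_{\mathfrak b}),\qquad G_{\mathfrak b}=\prod_iGL_{n_i}(D_i),
\]
where the groups $G_{\mathfrak b}$ do not depend on $R$, and each $D_i$ is a central division algebra over a finite extension $F_i$ of $F$, Brauer equivalent to $D\otimes_FF_i$. If $R$ is $\Zl$ or an algebraically closed field of characteristic $\ell$, the factors are the blocks of $\R_R(G)$. In that case every block of $G$ is equivalent to the principal block of one of the groups $G_{\mathfrak b}$.
\end{theorem}

\begin{proof}
Apply proposition \ref{prop:level0}, and then proposition \ref{prop:unip} to each factor of each $B_\Theta^\times$. Paragraph \ref{par:gen} takes care of products and of the extension to $R$. The last assertions follow from remark \ref{rmk:principal}.
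\end{proof}

\section{The blocks of $GL_n(F)$ and the Langlands transfer}\label{sec:split}

In this section $F$ has characteristic $0$ and $G=GL_n(F)$. We fix $q^{1/2}\in\Zl$ and use normalized parabolic induction $i_P$, for $P$ upper triangular, and the normalized Langlands correspondence. Let $\nu$ be the character of the Weil group $W_F$ corresponding to the absolute value.

Paragraphs \ref{par:facts}--\ref{par:alg} apply with the same proofs to finite products of such groups over different fields. A representation of the Weil group is then a tuple of representations, and Levi subgroups, twists and homomorphisms are formed factor by factor.

\subsection{Centres and Gelfand--Graev representations}\label{par:facts}

Let $I^\ell$ be the kernel of the map from the inertia group of $F$ to $\mathbb Z_\ell(1)$. Let $\phi$ be an $n$-dimensional smooth $\Ql$-representation of $I^\ell$ that extends to $W_F$. Let $X_\phi$ be the set of classes of semisimple smooth representations of $W_F$ extending $\phi$. By the Langlands correspondence, it is a finite union of Bernstein varieties of cuspidal supports.

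Let $\tau_1,\dots,\tau_t$ represent the $W_F$-orbits of irreducible constituents of $\phi$. Let $n_i$ be the multiplicity of $\tau_i$ and $W_{F_i}$ its stabilizer, and choose an extension $\tilde\tau_i$ of $\tau_i$ to $W_{F_i}$ with bounded image. Put
\[
G_\phi=\prod_iGL_{n_i}(F_i),\qquad\xi(s_1,\dots,s_t)=\bigoplus_i\Ind_{W_{F_i}}^{W_F}(\tilde\tau_i\otimes s_i).
\]
By Clifford theory, $\xi$ is an equivalence from tuples of representations of the groups $W_{F_i}/I^\ell$ to representations of $W_F$ whose restriction to $I^\ell$ involves only conjugates of the $\tau_i$. It commutes with twists by unramified characters of $W_F$, so it extends to Weil--Deligne representations. This is the transfer considered in \cite[1.2.3]{Dat17}.

Let $U$ be the upper unitriangular group, $\psi:U\to\Zl^\times$ a generic character, and $\V(V)=V_{U,\psi}$ the exact Whittaker functor. We use the following results.
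\begin{itemize}
\item[(G1)] The blocks $\R_\phi(G)$ of $\R_{\Zl}(G)$ are indexed by the classes of $\phi$. The irreducible $\Ql$-representations in $\R_\phi(G)$ are those whose semisimple parameter lies in $X_\phi$. The centre $Z_\phi$ of the block is torsion-free, and $(Z_\phi)_\Q$ is the ring of regular functions on $X_\phi$. The trivial $\phi$ gives the principal block. See \cite{Hel16a} and \cite[1.2.1]{Dat17}.
\item[(G2)] The ring $Z_\phi$ is the ring of invariant functions on the moduli scheme of parameters of \cite[\S9]{Hel20}; this is the main theorem of \cite{HM}. That scheme is constructed as the product of the schemes for the principal blocks of the $GL_{n_i}(F_i)$, with universal family given by $\xi$. Hence $\xi$ identifies $Z_\phi$ with the centre of the principal block of $G_\phi$. A different choice of $\tilde\tau_i$ amounts to a twist by a character in that block, and does not affect this statement.
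\item[(G3)] The component $\Gamma_\phi$ of $\ind_U^G\psi$ in $\R_\phi(G)$ is finitely generated and projective, it represents $\V$ on the block, and $\End(\Gamma_\phi)=Z_\phi$. See \cite[\S\S3, 5]{Hel16b}, and also \cite[\S5]{DHKM} and \cite[appendix A]{Han}.
\item[(G4)] If $P$ has Levi factor $M$, then $\V\circ i_P$ is isomorphic to the Whittaker functor of $M$. Cuspidal irreducible representations over $\Ql$ or $\Fl$ are generic \cite[III.1]{Vig96}. The functor $i_P$ is left adjoint to the Jacquet functor $r_{\overline P}$ \cite{Dat09}.
\end{itemize}
Some of these references work over the Witt vectors of $\Fl$. The statements pass to $\Zl$ by extension to a common faithfully flat overring and descent.

\subsection{Faithfulness of the Whittaker functor}

The following Fourier argument is in the spirit of the analysis of the mirabolic group in \cite{BZ}.

\begin{lemma}\label{lem:fourier}
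Let $\mathbf P$ be a finitely generated projective object of $\R_{\Zl}(G)$ and $A$ a $\Zl$-module. Every non-zero subrepresentation $V$ of $\mathbf P\otimes A$ has $\V(V)\ne0$.
\end{lemma}

\begin{proof}
The representation $\mathbf P$ is a direct summand of a finite sum of copies of $C_c^\infty(G,\Zl)$, on which $G$ acts by right translation. So it suffices to show that for every non-zero $f\in C_c^\infty(G,A)$ there are $x,y\in G$ such that
\begin{equation}\label{eq:whit}
\int_Uf(xuy)\psi(u)^{-1}\,du\ne0.
\end{equation}
After translating and restricting $f$, it suffices to prove the same statement with $G$ replaced by the mirabolic subgroup $\mathcal P_n=GL_{n-1}(F)\ltimes\mathcal N$, where $\mathcal N\cong F^{n-1}$. We use induction on $n$, the case $n=1$ being trivial.

We may assume that $f(1)\neq0$. Since $p$ is invertible, Fourier inversion holds for functions with values in $A$. So the Fourier transform of $f|_{\mathcal N}$ is a non-zero locally constant function, and it is non-zero at some non-trivial character. All such characters are conjugate under $GL_{n-1}(F)$. After conjugating $f$, the function
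\[
f'(g)=\int_{\mathcal N}f(gv)\psi(v)^{-1}\,dv\qquad(g\in\mathcal P_{n-1})
\]
is therefore non-zero at $1$. Apply the induction hypothesis to $f'$. The resulting element $y\in\mathcal P_{n-1}$ normalizes $\mathcal N$ and fixes $\psi|_{\mathcal N}$. So the resulting integral is \eqref{eq:whit} up to a power of $p$.

For a product of general linear groups, apply this argument to one factor after another.
\end{proof}

\begin{prop}\label{prop:sat}
Let $\mathbf P$ be finitely generated and projective. Then $\End(\mathbf P)_\Q$ acts faithfully on $\V(\mathbf P)_\Q$, and $\End(\mathbf P)$ consists of the elements that preserve $\V(\mathbf P)$.
\end{prop}

\begin{proof}
If $\V(f)=0$, the image of $f$ is killed by $\V$, so it is zero by lemma \ref{lem:fourier} with $A=\Ql$. Now suppose that $f$ preserves $\V(\mathbf P)$, and choose $a\ne0$ in $\Zl$ such that $af$ is integral. The map $\mathbf P\to\mathbf P/a\mathbf P$ induced by $af$ is killed by $\V$. It is zero by lemma \ref{lem:fourier} with $A=\Zl/a\Zl$. Hence $f$ is integral.
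\end{proof}

\subsection{The algebra $\Sc_\phi$}\label{par:alg}

A \emph{decomposition} of $\phi$ is a sequence $\lambda=(\phi_1,\dots,\phi_r)$ of classes of non-zero representations of $I^\ell$ that extend to $W_F$ and have sum $\phi$. It defines a standard parabolic subgroup $P_\lambda$, and a block of its Levi factor $M_\lambda$ with centre $Z_\lambda=\bigotimes_jZ_{\phi_j}$ and Gelfand--Graev representation $\Gamma_\lambda$. Put
\[
\widetilde X_\phi=\bigsqcup_\lambda X_{\phi_1}\times\dots\times X_{\phi_r},\qquad N_\phi=\prod_\lambda Z_\lambda .
\]
Thus $N_\phi$ is a ring of functions on $\widetilde X_\phi$. Direct sum of representations gives a finite map $\widetilde X_\phi\to X_\phi$, which makes $N_\phi$ a $Z_\phi$-algebra. Consider the divisor
\[
Y_\phi=\{(s_1,\dots,s_r)\in\widetilde X_\phi\mid\Hom_{W_F}(s_i\otimes\nu,s_j)\ne0\text{ for some }i\le j\}.
\]

\begin{defin}
Let $\mathfrak a_\phi\subset N_\phi$ be the ideal of functions vanishing on $Y_\phi$. Let $\Sc_\phi$ be the algebra of $Z_\phi$-linear endomorphisms of $N_\phi$ that preserve $\mathfrak a_\phi$.
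\end{defin}

For instance, take $n=2$ and the component of $\widetilde X_1$ formed by pairs of unramified characters, with ring $A=\Ql[x_1^{\pm1},x_2^{\pm1}]$. The ideal is generated by $x_1-qx_2$. The endomorphisms of $A$ that preserve it and are linear over the symmetric polynomials form the ring $A+A(x_1-qx_2)\partial$, where $\partial$ is the divided difference. This is the Iwahori--Hecke algebra in its polynomial representation.

Put $\mathbf P=\bigoplus_\lambda i_{P_\lambda}\Gamma_\lambda$ and $\E=\End(\mathbf P)$.

\begin{lemma}\label{lem:progen}
The representation $\mathbf P$ is a progenerator of $\R_\phi(G)$, and $\V(\mathbf P)=N_\phi$. The ring $N_\phi$ acts on $\mathbf P$ through the centres of the Levi subgroups, and the induced action on $\V(\mathbf P)$ is multiplication.
\end{lemma}

\begin{proof}
We have $\Hom(i_{P_\lambda}\Gamma_\lambda,V)=\Hom(\Gamma_\lambda,r_{\overline P_\lambda}V)$. This functor of $V$ is exact and commutes with direct sums, so $\mathbf P$ is projective and finitely generated. It lies in $\R_\phi(G)$, since it is torsion-free and $\mathbf P_\Q$ does.

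A simple object $V$ of the block has a Jacquet module with a cuspidal, hence generic, simple subquotient. So $V$ is a quotient of the representation induced from the Gelfand--Graev representation of some block of a Levi subgroup. That induced representation lies in a single block, which must be $\R_\phi(G)$, so it is one of the $i_{P_\lambda}\Gamma_\lambda$. The remaining assertions follow from (G3) and (G4).
\end{proof}

\begin{prop}\label{prop:rational}
The algebra $\E_\Q$, acting on $(N_\phi)_\Q$, is the algebra $\Sc'$ of all $(Z_\phi)_\Q$-linear endomorphisms that preserve $(\mathfrak a_\phi)_\Q$.
\end{prop}

\begin{proof}
We work over one Bernstein component $X$ of $X_\phi$, and write $Z$, $N$, $\mathfrak a$, $Y$ and $\E$ for the corresponding objects over $\Ql$. The varieties involved are products of symmetric powers of $\mathbb G_m$. So $Z$ and $N$ are regular, $N$ is a projective $Z$-module of finite rank, and $\mathfrak a$ is an invertible ideal of $N$. Hence $\Sc'=\End_Z(N)\cap\End_Z(\mathfrak a)$ is a reflexive $Z$-module.

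By \cite{BK}, $\E$ is Morita equivalent to a tensor product $H$ of affine Hecke algebras of type $A$, with centre $Z$. The eigenvalues of the Bernstein generators are coordinates on the cuspidal supports. A twist by $\nu$ multiplies a coordinate by the parameter of its factor or by the inverse of that parameter. Since $H$ is free over $Z$, the $Z$-module $\E$ is projective.

It therefore suffices to compare $\E$ and $\Sc'$ at the points $s\in X$ outside a closed subset of codimension at least $2$. Call a pair $(\tau,\tau\otimes\nu)$ of irreducible summands of $s$ \emph{linked}. We may assume that $s$ has no linked pair, or that $s$ is multiplicity-free with exactly one linked pair. We use Zelevinsky's classification \cite{Zel}. Let $\lambda_0=(\phi)$ be the trivial decomposition and $e\in\E$ the projection onto $\Gamma_\phi$. By (G3), $e\E e=Z$ and $\E e=N$.

\emph{First case: no linked pair.} The only irreducible representation with parameter $s$ is generic. So after localization at $s$ we have $\E e\E=\E$, and Morita theory gives $\E=\End_Z(N)$. No point of $Y$ lies above $s$, so this is also $\Sc'$.

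\emph{Second case: one linked pair.} We complete at $s$ and keep the same notation. The map $\widetilde X_\phi\to X_\phi$ is \'etale above $s$, so $N=\prod_xZ$, where $x$ runs over the fibre. Let $g\in Z$ be a reduced equation of the divisor along which the pair remains linked. Then
\[
\mathfrak a=\prod_{x\in Y}gZ\times\prod_{x\notin Y}Z.
\]
So $\Sc'$ consists of the matrices $(f_{yx})$ over $Z$ with $f_{yx}\in gZ$ whenever $y\in Y$ and $x\notin Y$.

The algebra $\E$ contains the idempotents $e_x$ of $N$. It therefore consists of the matrices whose $(y,x)$ entry lies in an ideal $\mathfrak b_{yx}=e_y\E e_x$ of $Z$. We have $\mathfrak b_{xx}=Z$, so the $e_x$ are primitive.

There are two irreducible representations with parameter $s$: a generic one $\pi$ and a non-generic one $\pi'$. For either of them, the $e_x$-part of the corresponding simple $\E$-module is the Whittaker space of the $x$-component of its Jacquet module $r_{\overline P_\lambda}$. The $x$-component is non-zero and generic for $\pi$ exactly when $\tau$ lies in the same term of $x$ as $\tau\otimes\nu$ or in an earlier one, that is, when $x\in Y$. For $\pi'$ it is non-zero and generic exactly when $x\notin Y$. Thus the $e_x$ fall into two conjugacy classes, according as $x$ is in $Y$ or not, and $\mathfrak b_{yx}=Z$ when $x$ and $y$ are in the same class.

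The point $x_0$ belonging to $\lambda_0$ lies in $Y$, and $\E e_{x_0}=N$. Hence $\mathfrak b_{yx}=Z$ for all $y$ whenever $x\in Y$. The remaining ideals, with $y\in Y$ and $x\notin Y$, are all equal to
\[
\mathfrak b=e_x\E e_y\E e_x\subset Z.
\]
This ideal is a Morita invariant, so we can compute it in the completion of $H$.

There the eigenvalues of the Bernstein generators $\theta_j$ form a free orbit of the Weyl group, with primitive idempotents $e'_\chi$ satisfying $e'_\chi He'_\chi=Z$. For a simple reflection $r_j$, the module $e'_{r_j\chi}He'_\chi$ is generated by the intertwining element $\iota_j$ of \cite[\S5]{Lus}. Up to a unit,
\[
\iota_j^2=(\theta_j-q'\theta_{j+1})(\theta_{j+1}-q'\theta_j),
\]
where $q'$ is the parameter of the factor. Choose $\chi$ such that the linked pair occupies the places $j$ and $j+1$. Then one factor of $\iota_j^2$ is a unit and the other is a unit times $g$. So $e'_\chi He'_{r_j\chi}He'_\chi=gZ$. In particular these two idempotents are not conjugate, and $\mathfrak b=gZ$. Hence $\E=\Sc'$ at $s$.
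\end{proof}

\begin{theorem}\label{thm:algebra}
The functor $\V$ identifies $\End(\mathbf P)$ with $\Sc_\phi$. Consequently $\Hom(\mathbf P,-)$ is a $Z_\phi$-linear equivalence
\[
\R_\phi(G)\simeq\Mod\text{-}\Sc_\phi .
\]
Over any commutative $\Zl$-algebra $R$, the corresponding factor of $\R_R(G)$ is equivalent to $\Mod\text{-}(\Sc_\phi\otimes R)$.
\end{theorem}

\begin{proof}
By propositions \ref{prop:sat} and \ref{prop:rational}, $\End(\mathbf P)$ consists of the elements of $\Sc'$ that preserve $N_\phi$. These form $\Sc_\phi$, because $\mathfrak a_\phi=N_\phi\cap(\mathfrak a_\phi)_\Q$. We conclude by lemma \ref{lem:progen} and paragraph \ref{par:gen}.
\end{proof}

\subsection{Compatibility with the transfer}

For a Frobenius-semisimple Weil--Deligne representation $\mathfrak m$, let $L(\mathfrak m)$ be the irreducible $\Ql$-representation with parameter $\mathfrak m$.

\begin{theorem}\label{thm:dat}
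For every $\phi$ and every choice of the extensions $\tilde\tau_i$, there is a $\Zl$-linear equivalence $\mathbf F$ from the principal block of $\R_{\Zl}(G_\phi)$ to $\R_\phi(G)$ such that
\[
\mathbf F(L(\mathfrak m))\cong L(\xi\mathfrak m)
\]
for every irreducible $\Ql$-representation $L(\mathfrak m)$ in that principal block.
\end{theorem}

\begin{proof}
The decompositions of $\phi$ and those of the trivial parameter of $G_\phi$ are both indexed by the matrices $(n_{ij})$ of non-negative integers with row sums $n_i$ and non-zero columns. The functor $\xi$ gives a bijection between the two varieties $\widetilde X$. By (G2), applied to $\phi$ and to each $\phi_j$, this bijection identifies the rings $Z$ and $N$. It identifies the divisors $Y$, because $\xi$ is fully faithful and commutes with the twist by $\nu$. So it identifies the algebras $\Sc$, and theorem \ref{thm:algebra} for $G_\phi$ and for $G$ gives an equivalence $\mathbf F$.

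This equivalence is linear over the centre, so it acts on semisimple parameters by $\xi$. It preserves genericity, which is detected by the idempotent attached to the trivial decomposition. A generic irreducible representation is determined by its semisimple parameter. So the theorem holds for generic representations.

In general, write $\mathfrak m=\delta_1\oplus\dots\oplus\delta_r$ with $\delta_j$ indecomposable. Let $S(\mathfrak m)$ be the representation parabolically induced from the essentially square-integrable representations attached to the $\delta_j$. For a tuple $\chi=(\chi_j)$ of unramified characters of $W_F$, put $\mathfrak m_\chi=\bigoplus_j\delta_j\otimes\chi_j$. For $\chi$ in a dense open set, $S(\mathfrak m_\chi)$ and $S(\xi\mathfrak m_\chi)$ are irreducible and generic, and so they correspond under $\mathbf F$.

Now $\mathbf P$ is a direct summand of a finite sum of representations $\ind_{K'}^G1$, with $K'$ an open pro-$p$-subgroup. So the trace of an element of $\Sc_\phi$ on $\Hom(\mathbf P,\pi)$, for $\pi$ of finite length, is the value of the character of $\pi$ on a fixed test function. The same holds for $G_\phi$. The traces of an element of $\Sc_\phi$ on the modules attached to $S(\mathfrak m_\chi)$ and to $S(\xi\mathfrak m_\chi)$ are therefore regular functions of $\chi$. They agree on a dense set, hence also at $\chi=1$. By linear independence of characters, $\mathbf F(S(\mathfrak m))$ and $S(\xi\mathfrak m)$ have the same composition factors.

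By \cite{Zel}, $L(\mathfrak m)$ is a composition factor of $S(\mathfrak m)$. The other factors are representations $L(\mathfrak n)$ with $\mathfrak n<\mathfrak m$, for a partial order on the finite set of parameters with given semisimplification. By induction we may assume that $\mathbf F(L(\mathfrak n))\cong L(\xi\mathfrak n)$ for $\mathfrak n<\mathfrak m$. The factor $L(\xi\mathfrak m)$ of $S(\xi\mathfrak m)$ is none of these, since $\xi$ is injective. So it is $\mathbf F(L(\mathfrak m))$.
\end{proof}

\begin{rmk}
Theorem \ref{thm:dat} is the conjecture of \cite[1.2.3]{Dat17} for $GL_n$. It extends factor by factor to products of restrictions of scalars of general linear groups, by the Shapiro lemma of \cite[\S2.3]{Dat17}. Dat shows there that this statement is equivalent to his conjecture \cite[1.2.2]{Dat17}, which therefore holds. Namely, let $\xi:{}^L\mathbf G'\to{}^L\mathbf G$ be an $L$-homomorphism between such groups, such that $\xi(W_F)$ has bounded projection to the dual group. If $\xi$ induces an isomorphism between the centralizers of $\phi'$ and $\xi\circ\phi'$, then there is an equivalence of $\Zl$-blocks $\R_{\phi'}(G')\simeq\R_{\xi\circ\phi'}(G)$ that interpolates the Langlands transfer.
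\end{rmk}

\begin{thebibliography}{DHKM24}
\small

\bibitem[Ber25]{Ber} R.~Berry, The derived $\ell$-modular unipotent block of $p$-adic $GL_n$, arXiv:2509.13088.

\bibitem[BZ77]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, Induced representations of reductive $p$-adic groups I, \emph{Ann. Sci. \'Ec. Norm. Sup.} 10 (1977).

\bibitem[BR03]{BR} C.~Bonnaf\'e and R.~Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003).

\bibitem[BM89]{BM} M.~Brou\'e and J.~Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, \emph{J. Reine Angew. Math.} 395 (1989).

\bibitem[BK99]{BK} C.~J. Bushnell and P.~C. Kutzko, Semisimple types in $GL_n$, \emph{Compositio Math.} 119 (1999).

\bibitem[Chi18]{Chi} G.~Chinello, Blocks of the category of smooth $\ell$-modular representations of $GL(n,F)$ and its inner forms: reduction to level $0$, \emph{Algebra Number Theory} 12 (2018); arXiv:1705.05261.

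\bibitem[Dat09]{Dat09} J.-F. Dat, Finitude pour les repr\'esentations lisses de groupes $p$-adiques, \emph{J. Inst. Math. Jussieu} 8 (2009).

\bibitem[Dat17]{Dat17} J.-F. Dat, A functoriality principle for blocks of $p$-adic linear groups, \emph{Contemp. Math.} 691 (2017); arXiv:1603.07238.

\bibitem[Dat18]{Dat18} J.-F. Dat, Equivalences of tame blocks for $p$-adic linear groups, \emph{Math. Ann.} 371 (2018); arXiv:1603.07226.

\bibitem[DF26]{DF} J.-F. Dat and J.~Fintzen, Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame $p$-adic groups, arXiv:2602.12333.

\bibitem[DHKM24]{DHKM} J.-F. Dat, D.~Helm, R.~Kurinczuk and G.~Moss, Local Langlands in families: the banal case, arXiv:2406.09283.

\bibitem[DS21]{DS} B.~Drevon and V.~S\'echerre, Block decomposition of the category of $\ell$-modular smooth representations of finite length of $GL(m,D)$, arXiv:2102.05898.

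\bibitem[Ete25]{Ete} A.~Eteve, Jordan decomposition, categorical traces and Deligne--Lusztig theory, arXiv:2501.04113.

\bibitem[GKV97]{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, Residue construction of Hecke algebras, \emph{Adv. Math.} 128 (1997).

\bibitem[Gre55]{Gre} J.~A. Green, The characters of the finite general linear groups, \emph{Trans. Amer. Math. Soc.} 80 (1955).

\bibitem[Han23]{Han} D.~Hansen, Beijing notes on the categorical local Langlands conjecture, arXiv:2310.04533.

\bibitem[Hel16a]{Hel16a} D.~Helm, The Bernstein center of the category of smooth $W(k)[GL_n(F)]$-modules, \emph{Forum Math. Sigma} 4 (2016).

\bibitem[Hel16b]{Hel16b} D.~Helm, Whittaker models and the integral Bernstein center for $GL_n$, \emph{Duke Math. J.} 165 (2016).

\bibitem[Hel20]{Hel20} D.~Helm, Curtis homomorphisms and the integral Bernstein center for $GL_n$, \emph{Algebra Number Theory} 14 (2020); arXiv:1605.00487.

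\bibitem[HKSS24]{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, Block decompositions for $p$-adic classical groups and their inner forms, arXiv:2405.13713.

\bibitem[HM18]{HM} D.~Helm and G.~Moss, Converse theorems and the local Langlands correspondence in families, \emph{Invent. Math.} 214 (2018).

\bibitem[HL94]{HL} R.~B. Howlett and G.~I. Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups, \emph{J. Algebra} 165 (1994).

\bibitem[JS95]{JS} A.~Joyal and R.~Street, The category of representations of the general linear groups over a finite field, \emph{J. Algebra} 176 (1995).

\bibitem[Lan21]{Lan} T.~Lanard, Equivalence of categories between coefficient systems and systems of idempotents, \emph{Represent. Theory} 25 (2021); arXiv:1912.06566.

\bibitem[LS23]{LS} T.-J. Li and J.~Shotton, On endomorphism algebras of Gelfand--Graev representations II, \emph{Bull. Lond. Math. Soc.} 55 (2023); arXiv:2205.05601.

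\bibitem[Lus89]{Lus} G.~Lusztig, Affine Hecke algebras and their graded version, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem[MS14]{MS} A.~M\'inguez and V.~S\'echerre, Types modulo $\ell$ pour les formes int\'erieures de $GL_n$ sur un corps local non archim\'edien, \emph{Proc. London Math. Soc.} 109 (2014).

\bibitem[Pon10]{Pon} K.~Ponto, \emph{Fixed point theory and trace for bicategories}, Ast\'erisque 333 (2010).

\bibitem[SS16]{SS} V.~S\'echerre and S.~Stevens, Block decomposition of the category of $\ell$-modular smooth representations of $GL_n(F)$ and its inner forms, \emph{Ann. Sci. \'Ec. Norm. Sup.} 49 (2016).

\bibitem[Soe90]{Soe} W.~Soergel, Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe, \emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem[Vig96]{Vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Progr. Math. 137, Birkh\"auser, 1996.

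\bibitem[Vig98]{Vig98} M.-F. Vign\'eras, Induced $R$-representations of $p$-adic reductive groups, \emph{Selecta Math.} 4 (1998).

\bibitem[Vig03]{Vig03} M.-F. Vign\'eras, Schur algebras of reductive $p$-adic groups I, \emph{Duke Math. J.} 116 (2003).

\bibitem[Zel80]{Zel} A.~V. Zelevinsky, Induced representations of reductive $p$-adic groups II, \emph{Ann. Sci. \'Ec. Norm. Sup.} 13 (1980).

\end{thebibliography}
\end{document}
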